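# Hirschowitz's conjecture on the formal principle: counterexamples, and a proof for vector bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hirschowitz conjectured in 1981 that the germ of a complex manifold along an unobstructed compact submanifold with globally generated normal bundle is determined by the formal neighborhood. We disprove this for rational curves in threefolds, and for rational curves in rational projective manifolds. We then prove the conjecture for all members of a family outside an explicit proper analytic subset. It follows that every globally generated vector bundle on a compact complex manifold satisfies the formal principle. We also show that formal isomorphisms converge along every member of an algebraic bracket-generating family.

## 1. Introduction

Let $A$ be a connected compact submanifold of a complex manifold $X$, with normal bundle $N$. Write $(A/X)_\ell$ for its infinitesimal neighborhoods and $(A/X)_\infty$ for its formal neighborhood.

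Following [Hw1], $A\subset X$ satisfies the *formal principle* if every formal isomorphism $(A/X)_\infty\to(\tilde A/\tilde X)_\infty$ agrees, to any prescribed finite order, with a biholomorphism of neighborhoods. It satisfies the formal principle *with convergence* if every such formal isomorphism converges. For a vector bundle, these terms refer to its zero section. Hirschowitz's conjecture [Hi] and its special case for bundles are stated in [Hw1] as follows.

**Conjecture I.** If $A$ is unobstructed (the Douady space is smooth at $[A]$) and $N$ is globally generated, then $A\subset X$ satisfies the formal principle.

**Conjecture II.** Every globally generated vector bundle on a compact complex manifold satisfies the formal principle.

These are instances of the sufficiency half of Cartan's equivalence problem. Hong and Morimoto [HM, §6] solve that problem for analytic structures of constant symbol that are involutive or of finite type. The structure carried by a family of submanifolds need not have any of these properties.

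### Previous results

Conjecture I is known when $N$ is trivial or ample, and when sufficiently many deformations of $A$ meet $A$ (Commichau–Grauert [CG] and Hirschowitz [Hi]; see the account in [Hw1]).

Using Morimoto's equivalence theory [Mo], Hwang [Hw1] proved it for a *general* deformation of $A$, provided the sections of $N$ separate points. He deduced Conjecture II under that hypothesis, and for bundles on Fano manifolds.

Hong and Hwang [HH] proved convergence for a *general* member of a bracket-generating family whose two tangent maps to Grassmann bundles are generically immersive. This extended [Hw2], which treats rational curves of Goursat type. That paper records Mok's question whether convergence can fail for a special member of such a family.

### New results

**Theorem 1.** Conjecture I is false.

**(a)** Let $N$ be a globally generated bundle on $\mathbb P^1$ that is neither trivial nor ample. There are two embeddings of $\mathbb P^1$ with normal bundle $N$ whose formal neighborhoods are isomorphic and whose germs of neighborhoods are not biholomorphic. For $N=\mathcal O(1)\oplus\mathcal O$, the example lies in a family of Goursat type.

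**(b)** For $N=\mathcal O(7)\oplus\mathcal O^{19}$, there is such a pair in which both ambient manifolds are smooth rational projective varieties.

Part (a) determines exactly which globally generated normal bundles force the formal principle for rational curves. It also answers Mok's question.

For the positive results, a *covering family* is a diagram of complex manifolds
$$K\xleftarrow{\ \rho\ }U\xrightarrow{\ \mu\ }X$$
in which $K$ is connected, $\rho$ is a proper submersion with connected fibers, $\mu$ embeds each fiber as a submanifold $A_k$, and $\mu$ is submersive somewhere. The member $A_k$ is *free* if $\mu$ is submersive along $\rho^{-1}(k)$. Under the hypotheses of Conjecture I, $A$ is a free member of its local Douady family.

Let $\mathcal L$ be the $\mathcal O_U$-module generated by the local vector fields killed by $d\rho$ or by $d\mu$, together with their iterated brackets. It is coherent, being an increasing union of coherent subsheaves of the tangent sheaf. Let $\mathcal L(u)\subset T_uU$ be its space of values at $u$, and put
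$$\delta(k)=\min_{u\in\rho^{-1}(k)}\operatorname{codim}\mathcal L(u),\qquad \Sigma=\{k\in K:\delta(k)>\min_K\delta\}.$$
The set $\Sigma$ consists of the $k$ whose fiber lies in the locus where $\mathcal L$ drops rank, so it is a proper closed analytic subset of $K$. By Frobenius' theorem, the family is *bracket-generating* in the sense of [HH] exactly when $\min\delta=0$.

**Theorem 2.** Let $A=A_k$ be a free member of a covering family, with $k\notin\Sigma$. Every formal map from $(A/X)_\infty$ to a complex manifold agrees, to any prescribed order, with a holomorphic map defined near $A$. In particular, $A\subset X$ satisfies the formal principle.

**Theorem 3.** Let $A=A_k$ be a member of a covering family, not necessarily free.

**(a)** If $\delta(k)=0$, every formal map from $(A/X)_\infty$ to a complex manifold converges.

**(b)** Suppose the family is bracket-generating and is a diagram of smooth algebraic varieties. Then $A\subset X$ satisfies the formal principle with convergence, even if $k\in\Sigma$.

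Theorems 2 and 3(a) remove the separation and immersivity hypotheses from the results of [Hw1] and [HH], and make the exceptional set explicit. Theorem 3(b) removes genericity as well. By Theorem 1(a), it fails without algebraicity.

**Corollary 4.** Conjecture II is true. Moreover, a globally generated bundle satisfies the formal principle with convergence if and only if it has no nonzero trivial direct summand.

**Corollary 5.** In Conjecture I, the formal principle holds with convergence if $H^0(A,N^*)=0$. Conjecture I is true when $\dim X\le2$, and when $X$ is a projective threefold.

### Methods and quoted results

We propagate jets along chains of members and then apply Artin's theorem to a jet parametrization. This strategy comes from CR geometry [BER, BRZ]. Here the compactness of $A$ replaces all nondegeneracy assumptions, and a finite map built from commutators gives the parametrization.

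The use of an irregular singular equation in Theorem 1(a) was suggested by the CR examples of Kossovskiy and Shafikov [KS]. Theorem 1(b) combines Nagata's group action [Na] with small divisors. Small divisors give the failure of the formal principle for elliptic curves with nontrivial degree-zero normal bundle, due to Arnold [Ar] and, in projective surfaces, to Filip and Tosatti [FT].

Besides standard analytic and algebraic geometry, we use three results.

* **Douady–Pourcin** [Do, Po]. For $\rho$ as above and a complex manifold $Y$, the functor sending $T\to K$ to the set of holomorphic maps $U\times_KT\to Y$ is represented by a complex space $H\to K$. The Zariski tangent space to the fiber $H_k$ at $h$ is $H^0(A_k,h^*TY)$.
* **Artin** [Art]. A formal solution $\hat\Lambda(b)$, vanishing at $0$, of convergent equations $E(b,\Lambda)=0$ can be approximated to any order by convergent solutions.
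* **Eakin–Harris** [EH]. If a holomorphic map germ $\mu$ is generically submersive, $g$ is a formal series, and $g\circ\mu$ converges, then $g$ converges.

## 2. Parametrizing formal maps

Fix a covering family, a member $A=A_0$, and a formal map $\psi:(A/X)_\infty\to Y$ to a manifold. Choose $u_0\in\rho^{-1}(0)$, coordinates $u=(k,a)$ centered at $u_0$ with $\rho(k,a)=k$, and coordinates on $Y$. Let $f(u)$ be the Taylor series of $\psi\circ\mu$ at $u_0$, and let $V_1,V_2,\dots$ be finitely many generators of $\ker d\mu$ there.

We write $j^nf$ for all derivatives of $f$ of order at most $n$, and $j^n_af$ for those taken in the variables $a$ only. A holomorphic function of a jet always means a germ at the value of that jet at $u=0$.

### The equations imposed by compactness

The $\ell$-th infinitesimal neighborhood of $\rho^{-1}(0)$ maps into $(A/X)_\ell$. Hence $\psi\circ\mu$ defines a formal section $s$ of $H\to K$ through $h_0=\psi|_A$. If $e(h,a)$ denotes the universal map in coordinates, then $f(k,a)=e(s(k),a)$.

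Consider the map germs
$$\iota_n(h,a)=\bigl(k(h),\,a,\,j^n_ae(h,a)\bigr).$$
The space $H^0(A,h_0^*TY)$ is finite-dimensional, so for large $r$ its elements are determined by their $r$-jets at $u_0$. Then $\iota_r$ is injective on the Zariski tangent space, and is therefore a closed embedding of germs. Let $g_1,g_2,\dots$ generate the ideal of its image. Since $\iota_r$ is an embedding, we can write
$$e(h,a+t)=F(t,\iota_r(h,a))$$
with $F=\sum F_\alpha t^\alpha/\alpha!$ holomorphic. Thus $f$ satisfies
$$g_i(u,j_a^rf)=0,\qquad \partial_a^\alpha f=F_\alpha(u,j^r_af)\ \text{ for all }\alpha,\qquad V_jf=0. \tag{S}$$
For $n\ge r$, the equations of order at most $n$ in the first two groups define the image $\mathcal R_n(Y)$ of $\iota_n$.

**Lemma 6.** Let $f_1$ be a convergent solution of (S) with $j_a^rf_1(0)=j_a^rf(0)$. Then $f_1=e(s_1(k),a)$ for a holomorphic section $s_1$ of $H$ through $h_0$. If $f_1\equiv f$ modulo $(k)^\ell$, then $s_1\equiv s$ modulo $(k)^\ell$. If $f$ itself converges, then $\psi$ converges.

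*Proof.* The first group of equations defines $s_1$ by
$$\iota_r(s_1(k),0)=(k,0,j_a^rf_1(k,0)).$$
This gives the congruence. The second group, at $a=0$, gives $f_1=e(s_1(k),a)$.

If $f$ converges, so does $s$, and $\psi\circ\mu$ is holomorphic near the whole fiber. By Eakin–Harris, $\psi$ converges at every point of $A$. ∎

### Propagation of jets

Call a holomorphic germ $g(t,u)$ with $g(0,u)=u$ *admissible* if
$$f(g(t,u))=G(t,u,j^Rf(u))$$
for some $R$ and some holomorphic $G$. Here $t$ is any finite set of variables.

Since $g(t,\cdot)$ is invertible, differentiation in $u$ expresses $(j^nf)(g(t,u))$ as a holomorphic function of $(t,u,j^{n+R}f(u))$. Hence compositions of admissible germs are admissible. The flows of the $\partial_{a_i}$ are admissible because $f(k,a+t)=F(t,u,j_a^rf(u))$. The flows of the $V_j$ are admissible because they preserve $f$.

Let $Z$ be an iterated bracket of length $m$ of these vector fields. The corresponding iterated commutator of their time-$t$ flows, suitably ordered, is an admissible germ
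$$c(t,u)=u+t^mZ(u)+O(t^{m+1}).$$
Composing these germs for brackets $Z_1,\dots,Z_d$, with independent times $t_i$, gives a germ $\Gamma$ with
$$\Gamma(t,u)=u+\sum_{i=1}^dt_i^{m_i}\tilde Z_i(t,u),\qquad \tilde Z_i(0,u)=Z_i(u), \tag{1}$$
$$f(\Gamma(t,u))=G(t,u,j^Rf(u)). \tag{2}$$
We may assume $R\ge r$.

**Proposition 7.** Suppose $\dim\mathcal L(u)=d$ for all $u$ near $u_0$. Choose coordinates $(y,b)$ centered at $u_0$ in which the leaves of $\mathcal L$ are the sets $b=\text{const}$. There are a convergent $P(y,b,\lambda)$ and a formal $\hat\Lambda(b)$, with $\hat\Lambda(0)=0$, such that
$$f(y,b)=P(y,b,\hat\Lambda(b)).$$

*Proof.* Choose brackets $Z_1,\dots,Z_d$ whose values form a basis of $\mathcal L(u_0)$. All the flows used preserve $b$. So
$$\gamma(t,b):=\Gamma(t,(0,b))$$
is a map from $(t,b)$-space to $(y,b)$-space preserving $b$. By (1), its components generate the ideal $(t_1^{m_1},\dots,t_d^{m_d},b)$.

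Thus $\gamma$ is a finite map between smooth germs of equal dimension, and is flat. Through $\gamma$, the ring $\mathbb C\{t,b,\lambda\}$ is a free $\mathbb C\{y,b,\lambda\}$-module with basis $t^\beta$, $0\le\beta_i<m_i$, for any extra variables $\lambda$. The same holds for formal series.

Put $\hat\Lambda(b)=(j^Rf)(0,b)-(j^Rf)(0,0)$. By (2), $f\circ\gamma=G_1(t,b,\hat\Lambda(b))$ with $G_1$ convergent. Expand
$$G_1(t,b,\lambda)=\sum_\beta P_\beta(\gamma(t,b),\lambda)\,t^\beta$$
and substitute $\lambda=\hat\Lambda(b)$. Because $\gamma$ preserves $b$, the result is an expansion of $f\circ\gamma$ in the basis $t^\beta$ over $\mathbb C[[y,b]]$. Comparing the coefficients of $1$ gives $f=P_0(y,b,\hat\Lambda(b))$. ∎

## 3. Proofs of Theorems 2 and 3(a) and the corollaries

**Proof of Theorem 3(a).** Choose $u_0$ with $\mathcal L(u_0)=T_{u_0}U$. There are no variables $b$ in Proposition 7, so $f$ converges. Apply Lemma 6. ∎

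**Proof of Theorem 2.** Since $0\notin\Sigma$, we can choose $u_0$ where $\mathcal L$ has maximal rank, so Proposition 7 applies.

Substitute $P(y,b,\lambda)$ into (S), treating $\lambda$ as a parameter. The derivatives in (S) are tangent to the leaves, and $P(y,0,0)=f(y,0)$. The substitution is therefore defined, and it yields convergent equations $E_i(y,b,\lambda)=0$. For the same reason, if $\Lambda(0)=0$, then $P(y,b,\Lambda(b))$ solves (S) exactly when all $E_i(y,b,\Lambda(b))$ vanish. No derivative of $\Lambda$ occurs.

The Taylor coefficients in $y$ of the $E_i$ generate an ideal of the Noetherian ring $\mathbb C\{b,\lambda\}$, and $\hat\Lambda$ is a formal zero of this ideal. By Artin's theorem, for every $\ell\geq1$ there is a convergent zero $\Lambda\equiv\hat\Lambda$ modulo $(b)^\ell$.

The $b_i$ are functions of $k$, since they are killed by the $\partial_{a_i}$. Hence $f_1=P(y,b,\Lambda(b))$ is a convergent solution of (S), congruent to $f$ modulo $(k)^\ell$. By Lemma 6, it extends to a holomorphic map near $\rho^{-1}(0)$, congruent to $\psi\circ\mu$ modulo $(k)^\ell$.

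Its differential kills $\ker d\mu$ near $u_0$, hence near the whole fiber by the identity theorem. Since $\mu$ is a submersion there and embeds the fiber, $f_1=\Psi\circ\mu$ for a unique holomorphic germ $\Psi$ along $A$.

Choose local sections of $\mu$ that send $A$ into $\rho^{-1}(0)$. Pulling the congruence back by them shows that $\Psi\equiv\psi$ modulo $\mathcal I_A^\ell$.

If $\psi$ is a formal isomorphism and $\ell\ge2$, then $\Psi$ is injective on $A$ and locally biholomorphic along $A$. It is therefore a biholomorphism of neighborhoods. ∎

**Lemma 8.** For a free member $A=A_k$, we have $\delta(k)\le h^0(A,N^*)$.

*Proof.* The map $d\mu$ induces a surjection $T_kK\otimes\mathcal O_A\to N$ with kernel $d\rho(\ker d\mu)|_A$. A covector annihilating $\mathcal L(u_0)$ has the form $\rho^*\alpha$ with $\alpha\in T_k^*K$. It annihilates all the brackets $(\operatorname{ad}\partial_a)^\beta V_j$ at $u_0$.

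Thus the functions $\alpha(d\rho V_j)$ on $A$ vanish to infinite order at $u_0$. So $\alpha$ vanishes on the above kernel over all of $A$. It defines a section of $N^*$, and this section determines $\alpha$. ∎

If $W$ is globally generated, a nonzero map $W\to\mathcal O$ sends some global section to $1$, and so it splits. Hence
$$W=\mathcal O^q\oplus W',\qquad q=h^0(W^*),\qquad H^0(W'^*)=0. \tag{3}$$

**Proof of Corollary 4.** Take $K=H^0(A,W)$, $U=K\times A$, and let $\mu$ be evaluation. Every member is free. Translations by sections act on this diagram, transitively on $K$. So $\delta$ is constant, $\Sigma$ is empty, and Theorem 2 applies.

If $q=0$ in (3), Lemma 8 and Theorem 3(a) give convergence. If $q>0$, a divergent formal automorphism of $(\mathbb C^q,0)$ gives a divergent automorphism of the formal neighborhood. ∎

**Proof of Corollary 5.** The first assertion follows from Lemma 8 and Theorem 3(a).

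If $N$ is trivial, then $\mu$ is locally biholomorphic near the fiber. So $\delta$ is constant near $[A]$, and Theorem 2 applies. Otherwise (3) gives $h^0(N^*)<\operatorname{rank}N$, which settles surfaces. In a threefold it gives $\delta([A])\le1$, so either $[A]\notin\Sigma$ or the family is bracket-generating. For projective $X$, apply Theorem 2 or Theorem 3(b), proved next, to an open subset of the Hilbert scheme. ∎

## 4. Algebraic families: proof of Theorem 3(b)

We need a variant of Malgrange's convergence criterion [Ma]. Let $\mathcal B=\mathbb C\{z,Y\}[1/z]$, where $Y\in\mathbb C^q$. Suppose $y\in z\mathbb C[[z]]^q$ solves $y'=\Phi(z,y)$ with $\Phi\in\mathcal B^q$. Define
$$\mathfrak a=\{g\in\mathcal B:g(z,y)=0\},$$
$$T=\{w\in\mathbb C((z))^q: g_Y(z,y)w=0\text{ for all }g\in\mathfrak a\},\qquad \nabla w=w'-\Phi_Y(z,y)w.$$

**Lemma 9.** If $T\otimes\mathbb C((z^{1/e}))$ has a basis killed by $\nabla$ for some $e$, then $y$ converges.

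*Proof.* Let $d=\dim T$. Choose $g\in\mathfrak a^{q-d}$ with $T=\ker g_Y(z,y)$. After substituting $z^e$ for $z$, we may assume that this kernel has a horizontal basis over $\mathbb C((z))$. Complete this basis to a matrix $\hat B\in GL_q(\mathbb C((z)))$ so that
$$g_Y(z,y)\hat B=(0\mid I),\qquad \hat B^{-1}(\Phi_Y(z,y)\hat B-\hat B')=(0\mid C).$$
Let $j\ge1$ bound the pole order of $C$. Choose a Laurent polynomial matrix $B$ so close to $\hat B$ that both identities hold for $B$ modulo $z^j\mathbb C[[z]]$.

Let $p$ be the Taylor polynomial of $y$ of degree $2M$. Substitute $Y=p+z^MBw$, with $w=(w_1,w_2)$ split as above. For large $M$, the equations $z^{-M}g=0$ and $Y'=\Phi$ become
$$w_2+z^jG_1(z,w)=0,\qquad w'=-\frac Mzw+z^{-j}C_1(z)w_2+G_2(z,w),$$
with $C_1,G_1,G_2$ holomorphic. Indeed, Taylor's formula shows that the constant terms, the nonlinear terms, and the errors from replacing $y$ by $p$ in the linear terms are divisible by $z^{M-c}$, with $c$ independent of $M$.

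The formal solution $w=z^{-M}B^{-1}(y-p)$ vanishes at $0$. By the implicit function theorem, $w_2=z^j\chi(z,w_1)$ with $\chi$ holomorphic. Therefore
$$zw_1'+Mw_1=zG_3(z,w_1)$$
with $G_3$ holomorphic. The left side multiplies the $n$-th coefficient by $n+M\ge1$. So $w_1$ is majorized by the convergent solution of $W=z\bar G_3(z,W)$, where $\bar G_3$ is a majorant of $G_3$. ∎

Now let the family be algebraic and bracket-generating, and let $\psi$ be a formal isomorphism onto $(\tilde A/\tilde X)_\infty$. Use the notation of §2 with target $\tilde X$. Take the coordinates on $U$ and $X$ to be algebraic (étale) coordinates, and take the $V_j$ algebraic. Then $f=\varphi\circ\mu$, where $\varphi$ is the Taylor series of $\psi$. By Lemma 6, it suffices to prove that $f$ converges.

**Step 1: a singular system of finite type.** Choose $d=\dim U$ brackets $Z_i$ that are independent over $\mathbb F=\operatorname{Frac}\mathbb C\{u\}$. By (1), the substitution $h=\Gamma(t,u)-u$ makes $\mathbb F[[t]]$ free over $\mathbb F[[h]]$, with basis $t^\beta$, $\beta_i<m_i$. The same holds over $\hat{\mathbb F}=\operatorname{Frac}\mathbb C[[u]]$.

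Take the coefficient of the basis element $1$ in (2). The left side gives $f(u+h)$. On the right, each coefficient in $h$ is a finite $\mathbb F$-linear combination of coefficients in $t$ of $G$. So, for every $\alpha$,
$$\Delta_\alpha(u)\,\partial^\alpha f=\Psi_\alpha(u,j^Rf), \tag{4}$$
where $\Delta_\alpha\ne0$ and $\Psi_\alpha$ are convergent.

**Step 2: an algebraic linear system.** Take $r$ large enough for both targets $\tilde X$ and $X$, the map to $X$ being the inclusion. Choose a dense affine open set $U^\circ$ in our coordinate domain on which:

* $\mu$ is smooth and $\mathcal L$ has full rank;
* $\mathcal E=\rho_*\mu^*TX$ is locally free and commutes with base change;
* for $n\ge r$, taking $n$-jets along the fibers embeds $\rho^*\mathcal E$ as a subbundle $\mathcal E_n$ of the relative jet bundle.

The last condition for $n=r$ implies it for all $n\ge r$. For sections $\zeta$ of $\mu^*TX$ on $U^\circ$, consider the algebraic linear system
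$$V_j\zeta=0,\qquad j_a^n\zeta\in\mathcal E_n\quad(n\ge r). \tag{L}$$

We claim that its formal solutions at any $u_1\in U^\circ$ form a finite-dimensional space of algebraic series.

A solution has the form $\zeta=\sum c_i(k)\sigma_i(k,a)$, where the $\sigma_i$ are a local basis of $\mathcal E$. The $c_i$ are recovered linearly from $j_a^r\zeta$. So $\zeta(k,a+t)$ is a linear function of $j_a^r\zeta(k,a)$, with algebraic coefficients independent of $\zeta$. Also, $\zeta$ is invariant under translations along the fibers of $\mu$, in étale coordinates adapted to $\mu$.

Both kinds of translation are algebraic germs. Repeating the construction of (1) and (2) with them gives
$$\zeta(\Gamma(t,u_1))=G(t)\,j^{R_1}\zeta(u_1),$$
where $\Gamma(\cdot,u_1)$ is a finite dominant algebraic germ and $G$ is a fixed matrix of algebraic series. This proves the claim.

Let $\mathcal M$ be the finitely generated $\mathcal D$-module defined by (L). Formal solutions at a point, with values in any extension field of $\mathbb C$, form the dual of the fiber of $\mathcal M$ there. By generic freeness applied to $\operatorname{gr}\mathcal M$, we can shrink $U^\circ$ so that $\mathcal M$ is free over $\mathcal O$. By the claim, it has finite rank and a fundamental system of algebraic solutions.

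After shrinking again, we obtain a finite étale cover $U'\to U^\circ$ and solutions $\zeta_1,\dots,\zeta_m$ on $U'$ with the following property. At every field-valued point of $U'$, their Taylor series form a basis of the formal solutions of (L).

**Step 3: comparison with (S).** Composition with $\psi$ identifies the completions of the spaces $H$ for the targets $X$ and $\tilde X$. This is because an Artinian deformation of the inclusion of $A$ factors through some $(A/X)_\ell$. Thus the prolongation of $\varphi$ identifies the completions of $\mathcal R_n(X)$ and $\mathcal R_n(\tilde X)$.

At a general $u$ near $u_0$, the tangent space to the fiber of $\mathcal R_n(X)$ over $u$, at the point $j_a^n\mu(u)$, is $\mathcal E_n(u)$. Consequently, under the substitution
$$W=D\varphi(\mu)\,\zeta,$$
every equation of (L) is an $\hat{\mathbb F}$-linear combination of the equations for $W$ obtained by linearizing (S) at $f$.

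**Step 4: restriction to a line.** Choose a vector $v$ such that the formal arc $u=zv$ has its generic point in $U^\circ$, and no denominator from Steps 1 and 3 vanishes identically on it. This excludes only countably many proper algebraic sets of vectors $v$.

Put $y(z)=(j^Rf)(zv)-(j^Rf)(0)$. By (4), $y$ solves an equation $y'=\Phi(z,y)$ as in Lemma 9. Moreover, all the series $(\partial^\alpha f)(zv)$ belong to the ring
$$\mathcal A=\{g(z,y):g\in\mathcal B\}\subset\mathbb C((z)).$$

Each $w\in T$ defines a derivation $D_w:\mathcal A\to\mathbb C((z))$ by $D_w(g(z,y))=g_Y(z,y)w$. For $x=g(z,y)$, the chain rule gives
$$(D_wx)'-D_w(x')=g_Y(z,y)\nabla w. \tag{5}$$
Taking $g\in\mathfrak a$ shows that $\nabla T\subset T$.

Apply $D_w$ to the coefficients in $h$ of $f(zv+h)$, and call the result $W_w(h)$. The map $w\mapsto W_w$ is linear. It is injective because the $R$-jet of $W_w$ at $h=0$ is $w$.

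The equations (S) and their derivatives are holomorphic in $j^Rf$ and polynomial in the higher derivatives, so $D_w$ obeys the chain rule on them. Hence $W_w$ solves the linearization of (S) at the point $zv$. By Step 3,
$$\zeta_w=D\varphi(\mu(zv+h))^{-1}W_w$$
is a formal solution of (L) at that point.

Let $\Theta=\partial_z-\sum v_i\partial_{h_i}$, which kills all functions of $zv+h$. By (5), $\Theta\zeta_w=\zeta_{\nabla w}$.

Over some field $\mathbb C((z^{1/e}))$, the point $zv$ lifts to $U'$. The series $\zeta_i(zv+h)$ are then a basis of the solutions of (L), and they are killed by $\Theta$. So $T\otimes\mathbb C((z^{1/e}))$ is a submodule of a trivial differential module, and is itself trivial. By Lemma 9, $f(zv)$ converges.

**Step 5: conclusion.** Write $f=\sum f_n$ as a sum of homogeneous polynomials. The closed sets
$$\{v:|f_n(v)|\le C^n\text{ for all }n\ge1\},\qquad C\in\mathbb N,$$
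cover the complement of a meager set. By Baire's theorem, one of them contains a closed ball $|v-v_0|\le\varepsilon$.

The value $f_n(v)$ is the coefficient of $\lambda^n$ in $f_n(v_0+\lambda v)$. Cauchy's inequality therefore gives $|f_n(v)|\le C^n$ for $|v|\le\varepsilon$. Thus $f$ converges. ∎

## 5. Proof of Theorem 1(a)

Write $N=N_+\oplus\mathcal O^q$, where $q\ge1$ and $N_+=\bigoplus\mathcal O(d_i)$ is nonzero, with all $d_i\ge1$. A rational curve with this normal bundle is unobstructed, since $H^1(N)=0$. We first treat $q=1$.

### A model

Let $M$ be glued from two affine spaces by
$$x'=1/x,\qquad y_i'=x^{-d_i}y_i,\qquad t'=t+x^{-d_1}y_1^2.$$
It contains the rational curves $C_T=\{y=0,\ t=T\}$. The following vector fields are holomorphic in both charts:
$$\partial_t,\qquad E=t\partial_t+\tfrac12\sum y_i\partial_{y_i},\qquad P=\partial_{y_1},\qquad Q=x^{d_1}\partial_{y_1}-2y_1\partial_t.$$
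We have $[P,Q]=-2\partial_t$, and $\partial_t$ commutes with $P$ and $Q$.

**Lemma 10.** Every holomorphic function near $C_T$ is constant. Every holomorphic vector field near $C_T$ extends to $M$.

*Proof.* By translation in $t$, we may assume $T=0$. Recall that $H^0(\operatorname{Sym}^nN_+^*)=0$ for $n\ge1$.

For any function $g$, the part linear in $y$ is a section of $N_+^*$ for each $t$, and so it vanishes. Thus $Pg$ and $Qg$ vanish on $\{y=0\}$. Applying this to the functions $Qg$ and $Pg$ shows that $\partial_tg=0$ there. So $g$ is constant on $\{y=0\}$. After subtracting this constant, a lowest nonzero term in $y$ would give a nonzero section of some $\operatorname{Sym}^nN_+^*$. Hence $g$ is constant.

Give $x,y_i,t$ the weights $0,1,2$. The gluing is homogeneous, so every homogeneous component of a vector field near $C_0$ is a global vector field. It suffices to show that the graded space $\mathfrak v$ spanned by the global homogeneous vector fields is finite-dimensional.

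Its graded pieces are finite-dimensional, and its degrees are bounded below. The kernel of $\operatorname{ad}\partial_t$ consists of the fields with coefficients independent of $t$. This kernel is finite-dimensional, because $H^0(\operatorname{Sym}^nN_+^*\otimes\mathcal O(d))=0$ for fixed $d$ and large $n$.

Let $\tau$ be the transpose of $\operatorname{ad}\partial_t$. By the graded Nakayama lemma, the graded dual $\mathfrak v^\vee$ is a finitely generated $\mathbb C[\tau]$-module. On the finite-dimensional space $\mathfrak v^\vee\otimes_{\mathbb C[\tau]}\mathbb C(\tau)$, the transposes of $\operatorname{ad}P$ and $\operatorname{ad}Q$ have commutator $2\tau$. Taking traces shows that this space is zero. So $\mathfrak v^\vee$ is a finitely generated torsion module, and is finite-dimensional. ∎

### Two neighborhoods

For $c\in\{0,1\}$, consider the vector field
$$V_c=E-cz\,\partial_t+z^2\partial_z$$
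on $M\times\mathbb C$. Along $C_1\times\{0\}$ it equals $\partial_t$. Let $X_c$ be its local orbit space near this curve.

Concretely, $X_c$ is glued from the slices $t=1$ and $t'=1$, over $|x|<2$ and $|x'|<2$, by
$$x'=1/x,\qquad y_i'=e^{s/2}x^{-d_i}y_i,\qquad z'=\frac z{1-sz}.$$
Here $s$ is the small time taken by the flow of $V_c$ to go from $t'=1+x^{-d_1}y_1^2$ to $t'=1$. It is holomorphic and divisible by $y_1^2$. So the curve $A=\{y=z=0\}$ has normal bundle $N_+\oplus\mathcal O$.

**They are formally isomorphic.** Euler's series $\hat g=\sum_{n\ge1}(n-1)!\,z^n$ satisfies $z^2\hat g'=\hat g-z$. The translation $t\mapsto t+\hat g(z)$ is a formal automorphism of $M\times\mathbb C$ along $C_1\times\{0\}$, and it carries $V_0$ to $V_1$. It induces an isomorphism $(A/X_0)_\infty\simeq(A/X_1)_\infty$.

**They are not biholomorphic.** Let $Z_c=\{z=0\}\subset X_c$. Let $L(z)$ be a primitive of $e^{1/z}/z$. It increases by $2\pi i$ along a positive loop around $0$. The formula
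$$(x,y,t,z)\longmapsto\bigl(x,\ e^{1/(2z)}y,\ e^{1/z}t+cL(z)\bigr)$$
is constant on the orbits of $V_c$. For fixed $z\neq0$ it is an automorphism of $M$. It therefore defines a locally biholomorphic map
$$\pi_c:X_c\setminus Z_c\to M.$$
The map $\pi_0$ is single-valued, and $\pi_1$ is multivalued. Continuation around $Z_1$ adds $2\pi i\,\pi_1^*\partial_t\neq0$ to the vector field $\pi_1^*E$.

Suppose $\Psi:(X_0,A)\to(X_1,A)$ is a biholomorphism of germs. The line bundle $\mathcal O(Z_1)$ is trivial on $A$. If the pullback of its defining section did not vanish on $Z_0$, the leading term of that restriction along $A$ would be a nonzero section of $\operatorname{Sym}^nN_+^*$ with $n\ge1$. Hence $\Psi(Z_0)=Z_1$.

For small $\varepsilon>0$, take a branch of $\eta=\Psi^*\pi_1^*E$ near the simply connected curve $A_\varepsilon=\{y=0,z=\varepsilon\}$. The map $\pi_0$ identifies a neighborhood of $A_\varepsilon$ with a neighborhood of $C_{\exp(1/\varepsilon)}$. By Lemma 10, $\eta$ is the pullback under $\pi_0$ of a global vector field on $M$. So $\eta$ has no monodromy around $Z_0$. This contradicts the monodromy of $\pi_1^*E$ around $Z_1$.

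### The remaining assertions

Lemma 10, applied near $A_\varepsilon$, also shows that holomorphic functions on the germ $(X_0,A)$ are constant.

For $q>1$, take $X_c\times\mathbb C^{q-1}$. A biholomorphism of these germs would carry $X_0\times0$ to $X_1\times0$, since the coordinates of $\mathbb C^{q-1}$ pull back to zero on $X_0\times0$. We have shown that this is impossible.

Finally, let $N=\mathcal O(1)\oplus\mathcal O$. The deformation space of $A\subset X_0$ has dimension three, and it carries the rank-two distribution $H^0(N_+)\subset H^0(N)$. Goursat type means that this distribution is not integrable [Hw2]. The distribution contains $d\rho(\ker d\mu)$. If it were integrable, a first integral would descend to a nonconstant function on $(X_0,A)$. Hence the family is of Goursat type. ∎

## 6. Proof of Theorem 1(b)

### Nine points and small divisors

Choose $\lambda$ on the unit circle, not a root of unity, with
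$$\liminf_{m\to\infty}|\lambda^m-1|^{1/m}=0. \tag{6}$$
Such numbers exist by Baire's theorem. Choose distinct $\alpha_1,\dots,\alpha_9\in\mathbb C^*$ with $\prod(-\alpha_i)=\lambda$. Define vectors in $\mathbb C^3$ by
$$p_i=\begin{cases}(1,\alpha_i,0),&i=1,2,3,\\(0,1,\alpha_i),&i=4,5,6,\\(\alpha_i,0,1),&i=7,8,9.\end{cases}$$
They give three points on each side of the triangle $w_1w_2w_3=0$ in $\mathbb P^2$. Let $e_1,e_2,e_3$ be the standard basis.

For $m\ge1$, let $\mathcal P_m$ be the space of forms of degree $3m$ with multiplicity at least $m-1$ at $p_1$ and at least $m$ at the other eight points. For $F\in\mathcal P_m$, let $F^\flat(w)$ be the coefficient of $\sigma^{2m+1}$ in $F(w+\sigma p_1)$. This is the term of order $m-1$ of $F$ at $p_1$. It is a form of degree $m-1$ on $\mathbb C^3/\mathbb Cp_1$.

**Lemma 11.** Every form of degree $m-1$ on $\mathbb C^3/\mathbb Cp_1$ is $F^\flat$ for some $F\in\mathcal P_m$. With $\kappa=\lambda/((\alpha_1-\alpha_2)(\alpha_1-\alpha_3))$, every $F\in\mathcal P_m$ satisfies
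$$(\lambda^m-1)F(e_2)=\alpha_1^{-1}\kappa^mF^\flat(e_2). \tag{7}$$

*Proof.* The multiplicity conditions determine the restrictions of $F$ to the three sides:
$$F(1,s,0)=\Bigl(F(e_2)+\frac\beta{s-\alpha_1}\Bigr)\prod_{i=1}^3(s-\alpha_i)^m,$$
$$F(0,1,s)=F(e_3)\prod_{i=4}^6(s-\alpha_i)^m,\qquad F(s,0,1)=F(e_1)\prod_{i=7}^9(s-\alpha_i)^m.$$
Expansion at $s=\alpha_1$ gives $F^\flat(e_2)=\beta(\alpha_1-\alpha_2)^m(\alpha_1-\alpha_3)^m$. Setting $s=0$ in the three formulas gives $F(e_2)=\lambda^m(F(e_2)-\beta/\alpha_1)$. This proves (7).

If $F^\flat=0$, then $\beta=F(e_2)=0$, and the formulas show that $F$ vanishes on the triangle. The quotient $F/(w_1w_2w_3)$ has multiplicity at least $m-1$ at all nine points. By induction, $F$ is a constant multiple of $(w_1w_2w_3)^m$. So the kernel of $F\mapsto F^\flat$ has dimension one. On the other hand,
$$\dim\mathcal P_m\ge\binom{3m+2}2-8\binom{m+1}2-\binom m2=m+1.$$
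The target has dimension $m$, so the map is surjective. ∎

### A formal invariant with no convergent substitute

Let $V=\mathbb C^{18}$ have coordinates $(a_i,b_i)$, $1\le i\le9$. Following Nagata, let
$$G=\Bigl\{g\in\mathbb C^9:\sum g_ip_i=0\Bigr\}\simeq\mathbb C^6$$
act on $V$ by $b_i\mapsto b_i+g_ia_i$, fixing the $a_i$. The rational map $\omega=\sum(b_i/a_i)p_i$ is invariant.

Grade polynomials by their degree in each pair $(a_i,b_i)$ and by their total degree in $b$. The infinitesimal action is homogeneous, so the homogeneous components of an invariant series are invariant.

An invariant of multidegree $(n_1,\dots,n_9;d)$, divided by $\prod a_i^{n_i}$, is a form of degree $d$ in the $b_i/a_i$ that is invariant under translation by $G$. It therefore equals $F(\omega)$ for a form $F$ of degree $d$. The degree of $F(\omega)$ in $b_i/a_i$ is $d-\operatorname{mult}_{p_i}F$.

Put $\Pi=a_2^2\cdots a_9^2$. It follows that the invariants of multidegree $(2m+1,2m,\dots,2m;3m)$ are exactly
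$$I_F=a_1^{2m+1}\Pi^mF(\omega),\qquad F\in\mathcal P_m.$$
They satisfy
$$I_F\equiv b_1^{2m+1}\Pi^mF^\flat(\omega)\pmod{a_1}. \tag{8}$$

Let $\ell(w)=w_2-\alpha_1w_1$, so that $\ell(p_1)=0$ and $\ell(e_2)=1$. Define the polynomial $R=b_1^2\,\Pi\,\ell(\omega)$ and the rational function
$$J=\frac{b_1^3\Pi}{1-R}=\sum_{m\ge1}b_1^{2m+1}\Pi^m\ell(\omega)^{m-1}.$$

**Lemma 12.** There is a formal invariant congruent to $J$ modulo $a_1$, but no convergent one.

*Proof.* By Lemma 11, choose $F_m\in\mathcal P_m$ with $F_m^\flat=\ell^{m-1}$. By (8), the invariant $\hat I=\sum I_{F_m}$ is congruent to $J$.

For any invariant congruent to $J$, the components of the above multidegrees are polynomials $I_{F_m}$ with $F_m^\flat=\ell^{m-1}$. Evaluate them at a point where all $a_i=1$ and $\omega=e_2$. If the invariant converged, Cauchy's inequalities would give $|F_m(e_2)|\le C^m$ for some $C$. But (7) gives
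$$|F_m(e_2)|=\frac{|\kappa|^m}{|\alpha_1|\,|\lambda^m-1|},$$
which contradicts (6). ∎

Both $R$ and $b_1^3\Pi$ are invariant modulo $a_1$. So the rational function
$$c(g,v)=\frac{J(gv)-J(v)}{a_1}$$
is regular wherever $R(v)\ne1$ and $R(gv)\ne1$. With $\hat f=(J-\hat I)/a_1\in\mathbb C[[v]]$, we have
$$c(g,v)=\hat f(gv)-\hat f(v). \tag{9}$$

### The two varieties

Choose a basis $\gamma_1,\dots,\gamma_6$ of $G$, and put $\tau(x,y)=y\sum_{j=1}^6x^{-j}\gamma_j\in G$. The gluing
$$x'=1/x,\qquad y'=x^{-7}y,\qquad v'=\tau(x,y)\cdot v$$
defines an algebraic vector bundle with fiber $V$ over the total space of $\mathcal O(7)$. In the total space of this bundle, let $B$ be the union of the Zariski open set $R(v)\ne1$ of the first chart and the Zariski open set $R(v')\ne1$ of the second.

Let $X=B\times\mathbb C$, with fiber coordinate $w$. Let $\tilde X\to B$ be the affine line bundle with gluing
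$$w'=w+c(\tau(x,y),v).$$
Both are smooth, rational and quasi-projective. By resolution of singularities, they are Zariski open in smooth rational projective varieties. In each, the curve $A=\{y=0,v=0,w=0\}$ has normal bundle $\mathcal O(7)\oplus\mathcal O^{19}$.

By (9), the substitutions $w\mapsto w+\hat f(v)$ and $w'\mapsto w'+\hat f(v')$ define an isomorphism $(A/X)_\infty\simeq(A/\tilde X)_\infty$.

To distinguish the germs, consider the space of differentials along $A$ of holomorphic functions defined near $A$. Let $n_0$ be the dimension of the space of invariant linear forms on $V$. On $X$, these forms and $w$ give $n_0+1$ independent differentials. We show that $\tilde X$ has at most $n_0$.

Let $\xi_j$ be the linear vector field on $V$ corresponding to $\gamma_j$, and put
$$\tilde\xi_j=\xi_j+\frac{\xi_jJ}{a_1}\,\partial_w.$$
Let $h$ be holomorphic near $A\subset\tilde X$. Write it as $h_0+yh_1+\cdots$ in the first chart and as $h_0+y'h_1'+\cdots$ in the second. The term $h_0$ depends only on $(v,w)$, because $\{y=0\}$ is a product with $\mathbb P^1$. Comparing the terms linear in $y$ gives
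$$h_1(x,v,w)=x^{-7}h_1'(1/x,v,w)+\sum_{j=1}^6x^{-j}\,\tilde\xi_jh_0.$$
The Laurent expansion in $x$ shows that $h_1=h_1'=0$, and that $\tilde\xi_jh_0=0$ for all $j$.

Suppose $\partial_wh_0(0)\ne0$. Then the level set of $h_0$ through $0$ is the graph of a convergent function $w=f(v)$, and every $\tilde\xi_j$ is tangent to it. This says that $\xi_j(J-a_1f)=0$ for all $j$, contradicting Lemma 12.

So $dh_0(0)$ is a linear form on $V$. It is invariant, because the linear part of $\tilde\xi_j$ is $\xi_j$. Hence $\tilde X$ has at most $n_0$ independent differentials, and the germs $(X,A)$ and $(\tilde X,A)$ are not biholomorphic. ∎

By Corollary 5 and Theorem 1(a), three is the least dimension in which Conjecture I fails. We do not know the least dimension in which it fails for projective $X$; it lies between 4 and 21.
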